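# $L^2$ Harmonic Forms on the Moduli Space of Higgs Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hausel's conjecture that the moduli space of Higgs bundles of coprime rank and degree, with its hyperkähler metric, carries no non-zero $L^2$ harmonic form. More generally, we determine the $L^2$ kernel of the Hodge–Dirac operator on smooth affine varieties, for Kähler potentials of squared-logarithmic or polynomial growth. The proof rests on a Hardy-type inequality and a trace lemma at infinity, and requires no asymptotic model of the metric.

## 1. Introduction and main results

We study the square-integrable zero modes of the Hodge–Dirac operator $d+d^*$ on a complete Riemannian manifold $M$, that is, the spaces of complex-valued forms
$$
\mathcal H^k(M):=\{h\in L^2(\Lambda^kT^*M):\ dh=0,\ d^*h=0\}.
$$
Their topological counterpart is
$$
H^k_!(M):=\operatorname{Im}\big(H^k_c(M,\mathbb C)\to H^k(M,\mathbb C)\big).
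$$

Our main example is the following. Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and let $E\to\Sigma$ be a Hermitian bundle of rank $r\ge2$ and degree $\ell$, with $\gcd(r,\ell)=1$. Consider connections $\nabla=A+\Psi$, where $A$ is unitary and induces a fixed connection on $\det E$, and $\Psi$ is a one-form with values in the trace-free Hermitian endomorphisms. *Hitchin's equations* are
$$
F_\nabla^0=0,\qquad d_A^*\Psi=0, \tag{1.1}
$$
where $F^0_\nabla$ is the trace-free part of the curvature. The solutions modulo special unitary gauge transformations form the *Hitchin moduli space* $\mathcal M$, of complex dimension $2(r^2-1)(g-1)$. The $L^2$ norm on $\Sigma$ induces a complete hyperkähler metric on $\mathcal M$. In one complex structure $\mathcal M$ parametrizes stable trace-free Higgs bundles with fixed determinant. In another it is a character variety, and hence affine; see [Hi1, Don, Co, Si].

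The interest in $L^2$ harmonic forms on such spaces comes from S-duality. In [Se], Sen predicted their number on the moduli spaces of monopoles, and in [VW] Vafa and Witten made a prediction for instantons. Segal and Selby tested Sen's prediction in [SS] by means of the lower bound $\dim\mathcal H^k\ge\dim H^k_!$. In [Ha1], Hausel proved that $H^*_!(\mathcal M)=0$ for $r=2$, and stated the conjecture that $\mathcal M$ has no non-zero $L^2$ harmonic form; see [Ha2] for higher rank.

In [Hi2], building on Gromov [G] and Jost and Zuo [JZ], Hitchin showed that such forms can occur only in the middle degree. On the topological side, Heinloth proved in [He] that $H_!^*$ vanishes for the $\mathrm{PGL}_r$ moduli spaces, as conjectured in [HRV].

On other hyperkähler manifolds, the middle degree has been treated through a precise description of the metric at infinity. This was done for gravitational instantons by Hausel, Hunsicker and Mazzeo [HHM], for Hilbert schemes of points by Kottke and Rochon [KR], and for generic quiver varieties by Dimakis and Rochon [DR]. For $\mathcal M$, the asymptotics of [MSWW, F] hold away from the singular fibres of the Hitchin fibration, so they do not cover the whole end. To the best of our knowledge, it was not even known that $\mathcal H^*(\mathcal M)$ is finite-dimensional.

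Here we prove the conjecture in every rank and genus.

Our argument has parallels with the work of Cassano and Pizzichillo [CP] on Dirac operators with Coulomb-type potentials. They use an exact algebraic identity to bring the operator within reach of weighted Hardy inequalities. They then attach finitely many boundary values to each element of the maximal domain, and read off the answer from a sesquilinear form in these values. At the threshold, where Hardy's inequality loses a logarithm, they pass to the limit along a well-chosen sequence.

Similar steps appear below, with the end of the manifold in place of the origin, and we use their limiting device in the critical case. There are no partial waves here, so the Hardy-type inequality needs a different proof. We derive it from the following consequence of the Kähler identities: on a compact Kähler manifold, the inverse of the spectral gap on forms is a Lipschitz function of the Kähler potential in the *uniform* norm, with an absolute constant (Proposition 2.2). This is why a rough two-sided bound on the potential can replace the asymptotics of the metric.

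We need some notation for the statements. We write $f_1\asymp f_2$ if $f_1/f_2$ lies between two positive constants. Kähler forms are normalized so that the Euclidean one is $\frac i2\sum dz_j\wedge d\bar z_j$. Thus $|df|^2=2|\partial f|^2$ for real $f$, and a $(1,0)$-form $\xi$ satisfies $i\xi\wedge\bar\xi\le\omega$ if and only if $|\xi|\le1$.

Let $M\subset\mathbb C^N$ be a closed, smooth, connected algebraic subvariety of dimension $n\ge1$. A *logarithmic exhaustion* of $M$ is a smooth strictly plurisubharmonic function $u:M\to[1,+\infty)$ such that
$$
u(z)\asymp\log(2+|z|). \tag{1.2}
$$
No bound on its derivatives is required.

**Theorem 1.1** (Sub-critical case). *Let $u$ be a logarithmic exhaustion of $M$, and give $M$ the Kähler form $\omega=i\partial\bar\partial u^2$. Then $\omega$ is complete and:*

*(i) $\mathcal H^k(M)=0$ for $k\ne n$;*

*(ii) the map $h\mapsto[h]$ is an isomorphism from $\mathcal H^n(M)$ onto $H^n_!(M)$.*

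**Theorem 1.2** (Critical case). *The same conclusions hold for $\omega=i\partial\bar\partial e^u$.*

The Hitchin metric falls under Theorem 1.1, and this leads to our main result.

**Theorem 1.3** (Hausel's conjecture). *Let $g\ge2$, $r\ge2$ and $\gcd(r,\ell)=1$. Then $\mathcal H^k(\mathcal M)=0$ for every $k$.*

The same then holds for the $\mathrm{PGL}_r$ moduli space, which is the quotient of $\mathcal M$ by a finite group of isometries. The critical case has the following applications.

**Corollary 1.4** (Subvarieties and quotients of flat space). *The conclusions of Theorem 1.1 hold for:*

*(i) every $M\subset\mathbb C^N$ as above, with the induced Euclidean metric;*

*(ii) every hyperkähler quotient $\big(m_{\mathbb R}^{-1}(0)\cap m_{\mathbb C}^{-1}(\zeta)\big)/G$ of $\mathbb H^q$. Here $G\subset\mathrm{Sp}(q)$ is compact, $m_{\mathbb R},m_{\mathbb C}$ are the homogeneous moment maps, $\zeta$ is $G$-invariant, and $G$ acts freely on the level set.*

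**Remark 1.5.** Part (ii) is a statement of Vafa–Witten type. It overlaps with [KR, DR], but the representation need not come from a quiver.

**Remark 1.6.** Some hypothesis on the potential is necessary: the Taub–NUT metric on $\mathbb C^2$ has a non-zero $L^2$ harmonic two-form, see [Hi2]. We make no claim about Sen's conjecture for monopoles.

## 2. Hardy-type inequalities and traces at infinity

We first prove an estimate on compact Kähler manifolds, and then apply it to compactifications of $M$.

Let $(X,\omega)$ be a compact Kähler manifold of positive dimension. Let $\Lambda$ be the adjoint of $\omega\wedge\cdot$, and write $\{P,Q\}=PQ+QP$. The Kähler identities [Dem, Chapter VI] state that
$$
[\Lambda,\partial]=i\bar\partial^*,\qquad[\Lambda,\bar\partial]=-i\partial^*,\qquad
\Box:=\{\partial,\partial^*\}=\{\bar\partial,\bar\partial^*\}=\tfrac12(d+d^*)^2 .
$$
We denote by $\tau(\omega)$ the inverse of the smallest positive eigenvalue of $\Box$, acting on forms of all degrees.

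**Lemma 2.1.** *Let $\varphi\in C^\infty(X,\mathbb R)$ and $W:=[\Lambda,\,i\partial\bar\partial\varphi\wedge\cdot\,]$. For every smooth form $v$,*
$$
|\langle Wv,v\rangle|\le5\,\|\varphi\|_\infty\,\|v\|\,\|\Box v\|. \tag{2.1}
$$

*Proof.* Regard $\varphi$ as a multiplication operator. Exterior multiplication by $\partial\bar\partial\varphi$ equals $\{\partial,[\bar\partial,\varphi]\}$. Since $\Lambda$ commutes with $\varphi$, the Kähler identities give
$$
W=\{\partial,[\partial^*,\varphi]\}-\{\bar\partial^*,[\bar\partial,\varphi]\}. \tag{2.2}
$$
Let $Q$ be either $\partial$ or $\bar\partial^*$. Then
$$
\langle\{Q,[Q^*,\varphi]\}v,v\rangle
=\langle\varphi v,QQ^*v\rangle-\langle Q^*Qv,\varphi v\rangle+\langle\varphi Qv,Qv\rangle-\langle\varphi Q^*v,Q^*v\rangle .
$$
Because $Q^2=0$ and $\{Q,Q^*\}=\Box$, we have
$$
\|QQ^*v\|^2+\|Q^*Qv\|^2=\|\Box v\|^2,\qquad \|Qv\|^2+\|Q^*v\|^2\le\|v\|\,\|\Box v\|.
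$$
So each term of (2.2) contributes at most $(\sqrt2+1)\|\varphi\|_\infty\|v\|\|\Box v\|$. ∎

**Proposition 2.2.** *If $\omega_0$ and $\omega_1=\omega_0+i\partial\bar\partial\varphi$ are Kähler forms on $X$, then*
$$
|\tau(\omega_1)-\tau(\omega_0)|\le10\,\|\varphi\|_\infty. \tag{2.3}
$$

**Remark 2.3.** The identity (2.2) underlies the Donnelly–Fefferman estimate [DF], where it is combined with a bound on $d\varphi$. For the Laplacian on functions, the first variation of an eigenvalue within a Kähler class was computed by Apostolov, Jakobson and Kokarev [AJK]. Formula (2.4) below is the Dolbeault version of the one used by Dodziuk [Dod].

*Proof.* For $t\in[0,1]$ let $\omega_t=\omega_0+t\,i\partial\bar\partial\varphi$, let $\|\cdot\|_t$ be its $L^2$ norm, and put $\tau(t)=\tau(\omega_t)$. Every positive eigenvalue of $\Box$ occurs on the image of $\bar\partial$. Hence
$$
\tau(t)=\sup_{0\ne\xi\in\operatorname{Im}\bar\partial}\ \inf_{\bar\partial\alpha=\xi}\frac{\|\alpha\|_t^2}{\|\xi\|_t^2}. \tag{2.4}
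$$

At a point, write $\omega_t=i\sum\zeta_j\wedge\bar\zeta_j$ and $i\partial\bar\partial\varphi=i\sum\nu_j\zeta_j\wedge\bar\zeta_j$. The logarithmic $t$-derivative of $|\zeta_I\wedge\bar\zeta_J|^2dV$ is $\sum_j\nu_j-\sum_{j\in I}\nu_j-\sum_{j\in J}\nu_j$. This is also the eigenvalue on $\zeta_I\wedge\bar\zeta_J$ of the operator $W_t$ of Lemma 2.1 for the metric $\omega_t$. Therefore, for a fixed form $v$,
$$
\frac d{dt}\|v\|_t^2=\langle W_tv,v\rangle_t .
$$
The operators $W_t$ are uniformly bounded, so (2.4) shows that $\tau$ is Lipschitz on $[0,1]$.

Let $t_0\in(0,1)$ be a point of differentiability of $\tau$. For the metric $\omega_{t_0}$, choose an eigenform $\xi\in\operatorname{Im}\bar\partial$ with eigenvalue $1/\tau(t_0)$, and put $\alpha=\tau(t_0)\bar\partial^*\xi$. Then $\alpha$ is an eigenform with the same eigenvalue, $\bar\partial\alpha=\xi$, and $\|\alpha\|_{t_0}^2=\tau(t_0)\|\xi\|_{t_0}^2$.

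If $\bar\partial\beta=0$, then $\langle\alpha,\beta\rangle_{t_0}=0$. Hence $|\langle\alpha,\beta\rangle_t|\le C|t-t_0|\,\|\beta\|_t$, and so $\|\alpha+\beta\|_t^2\ge\|\alpha\|_t^2-C^2|t-t_0|^2$. By (2.4),
$$
\tau(t)\ge\frac{\|\alpha\|_t^2-C^2|t-t_0|^2}{\|\xi\|_t^2},
$$
with equality at $t_0$. The two sides thus have the same derivative at $t_0$:
$$
\tau'(t_0)=\tau(t_0)\left(\frac{\langle W_{t_0}\alpha,\alpha\rangle_{t_0}}{\|\alpha\|_{t_0}^2}-\frac{\langle W_{t_0}\xi,\xi\rangle_{t_0}}{\|\xi\|_{t_0}^2}\right).
$$
By (2.1), each quotient has modulus at most $5\|\varphi\|_\infty/\tau(t_0)$. So $|\tau'|\le10\|\varphi\|_\infty$ almost everywhere, and (2.3) follows. ∎

From now until the end of Section 3, $M$ and $u$ are as in Theorems 1.1 and 1.2, and
$$
\omega=i\partial\bar\partial F(u),\qquad\text{where }F(t)=t^2\ \text{ or }\ F(t)=e^t .
$$

We fix a compactification. By Hironaka's theorem, blowing up the closure of $M$ in $\mathbb P^N$ along centres at infinity gives a smooth projective $X\supset M$ such that $D=X\setminus M$ is a normal crossing divisor with smooth components $D_1,\dots,D_m$. The pull-back $H$ of the hyperplane at infinity has support $D$. A large multiple of $H$ minus a suitable exceptional divisor is ample. So there is an ample divisor $\sum a_jD_j$ with all $a_j$ positive integers.

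Let $\sigma_j$ be the canonical section of $\mathcal O(D_j)$. For a Hermitian metric on this bundle put $t_j=-\log|\sigma_j|^2$. The Poincaré–Lelong formula reads
$$
i\partial\bar\partial t_j=\vartheta_j-2\pi[D_j],
$$
with $\vartheta_j$ smooth on $X$. By ampleness, we can choose the metrics so that $t_j\ge1$ and $\theta:=\sum a_j\vartheta_j$ is a Kähler form.

Put $s=\sum a_jt_j$, with the value $+\infty$ on $D$. Then $t_j\le s$, and $i\partial\bar\partial s=\theta$ on $M$. Since $H$ has support $D$, we have $s\asymp\log(2+|z|)$. Fix constants $C_0,C_1\ge1$ with
$$
C_0^{-1}u\le s\le C_0u,\qquad\vartheta_j\ge-C_1\theta ,
$$
and set
$$
\varepsilon:=\frac1{2mC_1},\qquad\theta_*:=\theta+\varepsilon\sum_j\vartheta_j\ \ge\ \frac\theta2 .
$$
Below, the constants $C$ do not depend on the parameter $T\ge2$, and $K:=4C_0F'(T)$.

**Lemma 2.4.** *For every $T\ge2$ there is a Kähler form $\omega_T$ on $X$ such that:*

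*(i) $\omega_T=\omega$ on $\{u\le T\}$;*

*(ii) $\omega_T=K\theta_*+i\partial\bar\partial\varphi_T$, with $\varphi_T\in C^\infty(X)$ and $\|\varphi_T\|_\infty\le CKT$.*

*Proof.* Choose a smooth convex $\tilde F$ on $[1,+\infty)$ with $\tilde F=F$ on $[1,T]$ and $0<\tilde F'\le2F'(T)$. Then $\tilde F(u)$ is strictly plurisubharmonic. As $F(1)\le F'(T)$, we have
$$
0\le\tilde F(u)\le2F'(T)u\le Ks/2 .
$$
Let $\widetilde{\max}$ be a regularized maximum [Dem, Lemma I.5.18]. It satisfies $\max\le\widetilde\max\le\max+1$, equals $\max$ when the arguments differ by at least $1$, and preserves smoothness and strict plurisubharmonicity. Put
$$
w:=\widetilde{\max}\big(\tilde F(u),\,K(s-2C_0T)\big),\qquad T_1:=6C_0T .
$$
On $\{u\le T\}$ the second argument is at most $-KC_0T$, so $w=F(u)$. On $\{s\ge T_1\}$ it exceeds the first by at least $KC_0T$, so $w=K(s-2C_0T)$. Thus $w-Ks$ extends smoothly to $X$, and $-2KC_0T\le w-Ks\le1$.

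We add one more term, which is needed for the trace lemma. Fix a smooth convex $\gamma:\mathbb R\to\mathbb R$ with $\gamma(x)=0$ for $x\le1$ and $\gamma(x)=x-2$ for $x\ge3$. The function $\psi_j:=\gamma(t_j-T_1)-t_j$ is smooth on $X$, and $|\psi_j|\le T_1+3$. Put
$$
\eta_j:=\vartheta_j+i\partial\bar\partial\psi_j=\gamma'(t_j-T_1)\,\vartheta_j+\gamma''(t_j-T_1)\,i\partial t_j\wedge\bar\partial t_j .
$$
Then $\eta_j\ge-C_1\theta$, and $\eta_j$ is supported in $\{t_j>T_1\}\subset\{s>T_1\}$. Define
$$
\varphi_T:=w-Ks+\varepsilon K\sum_j\psi_j,\qquad\omega_T:=K\theta_*+i\partial\bar\partial\varphi_T .
$$
The bound in (ii) holds by construction. On $\{s\le T_1\}$ we have $\omega_T=i\partial\bar\partial w>0$, which also gives (i). On $\{s>T_1\}$ we have
$$
\frac{\omega_T}K=\frac\theta2+\varepsilon\sum_j(\eta_j+C_1\theta)>0 . \tag{2.5}
$$
∎

We now write $\|\cdot\|_T$ for the $L^2$ norm of $(X,\omega_T)$, and $P_T$ for the orthogonal projection onto its harmonic forms.

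**Proposition 2.5** (Hardy-type inequality). *For all $T\geq 2$ and all smooth forms $v$ supported in $\{u<T\}$,*
$$
\|v-P_Tv\|_T^2\le C\,TF'(T)\int_M|(d+d^*)v|^2\,dV_\omega . \tag{2.6}
$$

*Proof.* By scaling, $\tau(K\theta_*)=K\tau(\theta_*)$. Proposition 2.2 and Lemma 2.4(ii) then give $\tau(\omega_T)\le CKT$. Now use $\|v-P_Tv\|_T^2\le\tau(\omega_T)\langle\Box v,v\rangle_T$ and Lemma 2.4(i). ∎

In terms of the length scale $R=F(T)^{1/2}$, the constant in (2.6) is of order $R^2$ in the sub-critical case, as in Hardy's inequality. In the critical case it is of order $R^2\log R$.

**Lemma 2.6** (Trace lemma). *Let $b$ be a smooth closed $(n-2)$-form on $D_j$. There is $C_b$ such that, for all large $T$ and all smooth closed $n$-forms $v$ on $X$,*
$$
\Big|\int_{D_j}v\wedge b\Big|\le C_b\,\big\|\mathbf 1_{X\setminus\{u\le T\}}\,v\big\|_T . \tag{2.7}
$$

*Proof.* Pull $b$ back to a closed form $\tilde b$ on a fixed closed tubular neighbourhood of $D_j$. For large $T$, the support of $\gamma(t_j-T_1)$ lies in the interior of this neighbourhood. As currents, $i\partial\bar\partial\gamma(t_j-T_1)=\eta_j-2\pi[D_j]$. Hence
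$$
2\pi\int_{D_j}v\wedge b=\int_Xv\wedge\tilde b\wedge\eta_j .
$$
Put $\hat\omega=\omega_T/K$. All the summands in (2.5) are non-negative, so on the support of $\eta_j$
$$
\theta\le2\hat\omega,\qquad-2C_1\hat\omega\le\eta_j\le\varepsilon^{-1}\hat\omega .
$$
Thus $|\tilde b\wedge\eta_j|_{\hat\omega}$ is bounded pointwise, uniformly in $T$. The volume of $(X,\hat\omega)$ does not depend on $T$, because $[\hat\omega]=[\theta_*]$. The $L^2$ norm of an $n$-form is unchanged when the metric is multiplied by a constant. Therefore $\|\tilde b\wedge\eta_j\|_T$ is bounded. Since $\eta_j$ vanishes on $\{u\le T\}$, the Cauchy–Schwarz inequality gives (2.7). ∎

## 3. Proof of Theorems 1.1 and 1.2

We treat the two cases together. Since $u$ is plurisubharmonic, $\omega\ge F''(u)\,i\partial u\wedge\bar\partial u$, that is,
$$
|\partial u|^2\le1/F''(u). \tag{3.1}
$$
The proper function $F(u)^{1/2}$ therefore has bounded gradient, and $\omega$ is complete.

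Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,+\infty)$. Define
$$
\begin{aligned}
&\chi_T=\chi(u/T),&&S_T=\{T/2\le u<T\}&&\text{if }F(t)=t^2,\\
&\chi_T=\chi(u-T+1),&&S_T=\{T-1\le u<T\}&&\text{if }F(t)=e^t .
\end{aligned}
$$
By (3.1) we have, respectively,
$$
|d\chi_T|^2\le CT^{-2}\,\mathbf 1_{S_T},\qquad|d\chi_T|^2\le Ce^{-T}\,\mathbf 1_{S_T}. \tag{3.2}
$$

The next lemma is the known argument of [G, JZ, Hi2], which we include for completeness.

**Lemma 3.1.** *Every $h\in\mathcal H^k(M)$ satisfies $\omega\wedge h=0$, and $h=0$ if $k\ne n$.*

*Proof.* The form $\omega\wedge h$ is in $L^2$ and is annihilated by the Laplacian. By completeness it is coclosed. Put $\beta=i\bar\partial F(u)$, so that $d\beta=\omega$. By (3.1) and (3.2), $|\beta|\,|d\chi_T|\le C\mathbf 1_{S_T}$. Pairing the identity
$$
\chi_T\,\omega\wedge h=d(\chi_T\beta\wedge h)-d\chi_T\wedge\beta\wedge h
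$$
with $\omega\wedge h$ gives $\int\chi_T|\omega\wedge h|^2\le C\int_{S_T}|h|^2$, which tends to $0$. Hence $\omega\wedge h=0$. Exterior multiplication by $\omega$ is injective in degrees $k<n$, and the Hodge star reduces $k>n$ to this case. ∎

We next attach to each $h\in\mathcal H^n(M)$ a vector in a fixed finite-dimensional space. Let
$$
\mathcal P:=\{c\in H^n(X,\mathbb C):c\cup[\theta_*]=0\},\qquad
B(c):=(-1)^{n(n-1)/2}\int_X\mathsf Cc\cup\bar c ,
$$
where $\mathsf C$ is multiplication by $i^{p-q}$ on $H^{p,q}$. By the Hodge–Riemann relations, $B$ is positive definite on $\mathcal P$. Moreover, if $v$ is an $\omega_T$-harmonic $n$-form with $\omega_T\wedge v=0$, then
$$
[v]\in\mathcal P,\qquad B([v])=\|v\|_T^2 . \tag{3.3}
$$
Neither $\mathcal P$ nor $B$ depends on $T$.

**Proposition 3.2.** *For every $h\in\mathcal H^n(M)$ there is $c\in\mathcal P$ such that:*

*(i) $B(c)=\|h\|^2_{L^2(M)}$;*

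*(ii) $c|_M=[h]$;*

*(iii) $c|_{D_j}=0$ for $j=1,\dots,m$.*

*Proof.* We have $|(d+d^*)(\chi_Th)|=|d\chi_T|\,|h|$. Put $h_T:=P_T(\chi_Th)$. We claim that, along some sequence $T\to+\infty$,
$$
\|\chi_Th-h_T\|_T\to0 . \tag{3.4}
$$

*Case $F(t)=t^2$.* By (2.6) and (3.2), $\|\chi_Th-h_T\|_T^2\le C\int_{S_T}|h|^2$, which tends to $0$.

*Case $F(t)=e^t$.* The same estimates give $\|\chi_Th-h_T\|_T^2\le CT\int_{S_T}|h|^2$. For integer $T$ the sets $S_T$ are disjoint, so $\sum_T\int_{S_T}|h|^2<+\infty$. Since $\sum_T1/T$ diverges,
$$
\liminf_{T\to+\infty}\ T\int_{S_T}|h|^2=0 .
$$
This is the device used at the threshold in [CP, Theorem 1.1(ii)], and it proves the claim.

From now on $T$ runs along such a sequence. By Lemma 3.1, $\omega_T\wedge\chi_Th=0$. Since $P_T$ commutes with $\omega_T\wedge\cdot$, also $\omega_T\wedge h_T=0$. By (3.3) and (3.4), $[h_T]\in\mathcal P$ and $B([h_T])\to\|h\|^2$. After passing to a subsequence, $[h_T]$ converges to a class $c\in\mathcal P$, which satisfies (i).

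By (3.4) and Lemma 2.4(i), $h_T\to h$ in $L^2_{loc}(M)$. So $c|_M$ and $[h]$ have the same pairing with every compactly supported closed form. Poincaré duality on $M$ gives (ii).

Finally, $\chi_Th$ vanishes outside $\{u\le T\}$. For every closed $(n-2)$-form $b$ on $D_j$, Lemma 2.6 therefore gives
$$
\Big|\int_{D_j}h_T\wedge b\Big|\le C_b\|h_T-\chi_Th\|_T\to0 .
$$
Poincaré duality on $D_j$ gives (iii). For $n=1$, (iii) is trivial. ∎

We shall use the following theorem of Deligne [Del, Corollaire 8.2.8]. If $\iota_j:D_j\to X$ are the inclusions and $\iota_{j*}$ the Gysin maps, then
$$
\ker\big(H^n(X)\to H^n(M)\big)=\sum_j\iota_{j*}H^{n-2}(D_j). \tag{3.5}
$$

*Proof of Theorems 1.1 and 1.2.* Completeness and part (i) have been proved. Let $h\in\mathcal H^n(M)$, and let $c$ be given by Proposition 3.2.

By (iii) and (3.5), $c$ pairs to zero with the kernel of $H^n(X)\to H^n(M)$. So $c$ lies in the image of the transposed map $H^n_c(M)\to H^n(X)$. Hence $[h]=c|_M\in H^n_!(M)$.

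Suppose that $[h]=0$. Then $c=\sum\iota_{j*}b_j$ by (3.5). Restriction to $D_j$ commutes with $\mathsf C$, so
$$
\|h\|^2=B(c)=\pm\sum_j\int_{D_j}\mathsf C(c|_{D_j})\cup\bar b_j=0 .
$$
Thus $h\mapsto[h]$ is injective.

Surjectivity is the standard lower bound used in [SS]. Let $\alpha$ be a smooth closed $n$-form with compact support. By Kodaira's decomposition, $\alpha=h+\lim d\beta_k$ in $L^2$, with $h\in\mathcal H^n(M)$ and $\beta_k$ smooth and compactly supported. Then $\alpha-h$ pairs to zero with all compactly supported closed forms, so $[\alpha]=[h]$. ∎

## 4. Proof of Theorem 1.3 and Corollary 1.4

We begin with two standard facts about Kähler quotients.

The first concerns potentials. Let $\mu$ be an invariant Kähler potential on a space with complex structure $J$. Suppose that, along the level set being divided, $d\mu\circ J$ vanishes on the tangent spaces to the orbits. Then this one-form descends to the quotient. Since the horizontal spaces are $J$-invariant, it descends to $d\mu\circ J$ for the induced function $\mu$. Taking its differential shows that $\mu$ is a potential for the quotient metric. Moreover, $|d\mu|$ can only decrease on passing to the quotient.

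The second is the Kempf–Ness theorem [KN]. Let $V$ be a finite-dimensional unitary representation of a compact group $G$. The vectors of minimal norm in their $G_{\mathbb C}$-orbit form a closed cone $\mathcal K$, the zero set of the homogeneous moment map. An orbit meets $\mathcal K$ if and only if it is closed. Let $z=(z_1,\dots,z_N)$ be homogeneous generators of $\mathbb C[V]^{G_{\mathbb C}}$, of degrees $k_j\ge1$.

**Lemma 4.1.** *For $x\in\mathcal K$ we have $\log(2+|x|)\asymp\log(2+|z(x)|)$.*

*Proof.* One inequality holds because $z$ is polynomial. For the other, invariants separate closed orbits, so $z$ does not vanish on the compact set $\mathcal K\cap\{|x|=1\}$. By homogeneity, $|x|\le C\sum_j|z_j(x)|^{1/k_j}$ on $\mathcal K$. ∎

We now turn to $\mathcal M$, with the complex structure $J$ given by multiplication by $i$ on the variations of $\nabla$. By the non-abelian Hodge correspondence [Hi1, Don, Co, Si], holonomy identifies $(\mathcal M,J)$ with
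$$
\Big\{x=(A_1,B_1,\dots,A_g,B_g)\in\mathrm{SL}_r(\mathbb C)^{2g}:\ \prod_jA_jB_jA_j^{-1}B_j^{-1}=\zeta_r\,\mathrm{Id}\Big\}\Big/\mathrm{SL}_r(\mathbb C).
$$
Here $\zeta_r$ is a primitive $r$-th root of unity determined by $\ell$, and the action is by conjugation. All these tuples are irreducible, their orbits are closed, and the quotient is a smooth connected affine variety; see [HRV]. We embed it in $\mathbb C^N$ by generators $z$ of the invariants of $V=\mathrm{Mat}_r(\mathbb C)^{2g}$.

**Proposition 4.2.** *Let $\mu=\|\Psi\|^2_{L^2(\Sigma)}$. Then $u=(1+\mu)^{1/2}$ is a logarithmic exhaustion of $(\mathcal M,J)$, and the Kähler form of the Hitchin metric is $\omega=i\partial\bar\partial u^2$.*

*Proof.* That $\mu$ is a potential is due to Hitchin [Hi1]; we check the normalization. The space of connections is a flat complex affine space, on which $\mu$ is the squared norm of the Hermitian part. On $\mathbb C$ one has $i\partial\bar\partial(\operatorname{Re}z)^2=\frac i2dz\wedge d\bar z$. So on this space $\omega=i\partial\bar\partial\mu$ and $|d\mu|^2=4\mu$.

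Let $\nabla\xi$ be a gauge direction, with $\xi$ skew-Hermitian. The Hermitian part of $i\nabla\xi$ is $i\,d_A\xi$, so by (1.1)
$$
d\mu(J\nabla\xi)=2\langle\Psi,i\,d_A\xi\rangle=0 .
$$
Hence on $\mathcal M$ we have $\omega=i\partial\bar\partial\mu=i\partial\bar\partial u^2$ and $i\partial\mu\wedge\bar\partial\mu\le2\mu\,\omega$. It follows that
$$
i\partial\bar\partial u=\frac1{2u}\Big(\omega-\frac{i\partial\mu\wedge\bar\partial\mu}{2(1+\mu)}\Big)>0 .
$$

It remains to prove (1.2). We use the well-known comparison between energy and displacement. Let $Y=\mathrm{SL}_r(\mathbb C)/\mathrm{SU}(r)$, which is simply connected and non-positively curved, with base point $o$. The tuple $x$ defines an isometric action $\rho$ of $\pi_1(\Sigma)$ on $Y$. With $a$ ranging over the $2g$ standard generators, put
$$
\delta_y:=\max_a\operatorname{dist}(y,\rho(a)y),\qquad\delta:=\inf_{y\in Y}\delta_y .
$$
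For $k\in\mathrm{SL}_r(\mathbb C)$ one has $1+\operatorname{dist}(o,ko)\asymp\log(2+|k|)$. Hence $1+\delta_y\asymp\log(2+|kxk^{-1}|)$ for $y=k^{-1}o$. Taking the infimum over $k$ and using Lemma 4.1, we get
$$
1+\delta\asymp\log(2+|z(x)|). \tag{4.1}
$$

Fix a conformal metric on $\Sigma$. A solution of (1.1) defines a $\rho$-equivariant harmonic map $f:\tilde\Sigma\to Y$. Its energy is a fixed multiple of $\mu$, and is minimal among equivariant Lipschitz maps [Don, Co]. The Bochner formula of Eells and Sampson [ES] gives $\operatorname{div}\operatorname{grad}|df|^2\ge-C|df|^2$ on $\Sigma$, with $C$ independent of $\rho$. By the mean value inequality, $\sup|df|^2\le C\mu$. Therefore $\delta\le C\sqrt\mu$.

For the converse, fix a smooth triangulation of $\Sigma$, an ordering of its vertices, and one lift of each vertex. Given $y\in Y$, send these lifts to $y$ and extend equivariantly to all vertices of $\tilde\Sigma$. The images of the vertices of any triangle are at mutual distance at most $C\delta_y$, because the corresponding group elements differ by words of bounded length. Extend over the edges by geodesics, and over each triangle by geodesic coning from its first vertex. By convexity of the distance in $Y$, the resulting equivariant map is $C\delta_y$-Lipschitz. Minimality gives $\mu\le C\delta_y^2$, and hence $\mu\le C\delta^2$.

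Thus $u\asymp1+\delta$, and (4.1) completes the proof. ∎

The remaining ingredient is topological. For $r=2$ it is Hausel's theorem [Ha1]. In general we deduce it from Heinloth's.

**Proposition 4.3.** *Let $n=\dim_{\mathbb C}\mathcal M$. Then $H^n_!(\mathcal M)=0$.*

*Proof.* View $\mathcal M$ as the space of stable trace-free Higgs bundles $(\mathcal E,\phi)$ with fixed determinant, where $\phi:\mathcal E\to\mathcal E\otimes\Omega$ and $\Omega$ is the canonical bundle of $\Sigma$. The group $\Gamma$ of $r$-torsion points of $\operatorname{Jac}(\Sigma)$ acts by tensor product. Heinloth's theorem [He] states that $H^*_c(\mathcal M/\Gamma)\to H^*(\mathcal M/\Gamma)$ is zero. So it suffices to show that $\Gamma$ acts trivially on $H^n(\mathcal M)$.

The locus $\mathcal N\subset\mathcal M$ where $\phi$ is nilpotent is projective of dimension $n/2$, and restriction $H^*(\mathcal M)\to H^*(\mathcal N)$ is an isomorphism; see [La, He]. We must therefore show that $\Gamma$ preserves each irreducible component of $\mathcal N$.

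We use the stratification by Jordan type. For a coherent sheaf $\mathcal E$ with nilpotent $\phi$, put $\mathcal E_k=\phi^k(\mathcal E\otimes\Omega^{-k})\subset\mathcal E$. For $k\ge1$, let $\mathcal F_k$ be the kernel of the surjection
$$
\mathcal E_{k-1}/\mathcal E_k\to(\mathcal E_k/\mathcal E_{k+1})\otimes\Omega
$$
induced by $\phi$. The *Jordan type* is the sequence of ranks and degrees $(r_k,\ell_k)$ of the $\mathcal F_k$. In the Grothendieck group, $[\mathcal E]=\sum_k\sum_{p=0}^{k-1}[\mathcal F_k\otimes\Omega^p]$. Hence
$$
r=\sum_kkr_k,\qquad\ell=\sum_kk\big(\ell_k+(k-1)(g-1)r_k\big).
$$
Since $r$ and $\ell$ are coprime,
$$
\gcd\{k:(r_k,\ell_k)\ne(0,0)\}=1. \tag{4.2}
$$

By Mozgovoy and Schiffmann [MS] (see also [Bo]), the stack $\mathfrak S$ of nilpotent Higgs sheaves of a given Jordan type is an iterated vector bundle stack over the product of the stacks of coherent sheaves of classes $(r_k,\ell_k)$. In particular it is smooth and irreducible. Suppose its open stable locus is non-empty, and let $S$ be the smooth irreducible variety of its stable points. Let $S^0=S\cap\mathcal M$, a fibre of $\det:S\to\operatorname{Pic}^\ell(\Sigma)$. The finitely many sets $S^0$ are $\Gamma$-invariant and cover $\mathcal N$. So it is enough to prove that each is irreducible.

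Tensor product identifies $S$ with $(S^0\times\operatorname{Jac}(\Sigma))/\Gamma$. Thus $S^0$ is smooth, and $\Gamma$ permutes its connected components transitively. Suppose there is more than one, and let $\Gamma'\subsetneq\Gamma$ be the stabilizer of a component. Then $\det$ lifts to the non-trivial connected covering
$$
\operatorname{Jac}(\Sigma)/\Gamma'\to\operatorname{Jac}(\Sigma)/\Gamma\cong\operatorname{Pic}^\ell(\Sigma).
$$
Hence some non-trivial rank one local system $\kappa$ on $\operatorname{Pic}^\ell(\Sigma)$ pulls back to the trivial one on $S$. As $\mathfrak S$ is smooth and the stable locus is Zariski open and dense, $\det^*\kappa$ is trivial on all of $\mathfrak S$.

Take $j$ with $(r_j,\ell_j)\ne(0,0)$. Fix sheaves $\mathcal F_k$ of class $(r_k,\ell_k)$ for $k\ne j$. For $x\in\Sigma$ put $\mathcal F_j=\mathcal F'\oplus\mathcal O_x$, where $\mathcal O_x$ is the skyscraper sheaf and $\mathcal F'$ is a fixed sheaf of class $(r_j,\ell_j-1)$. Let
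$$
\mathcal E=\bigoplus_k\bigoplus_{p=0}^{k-1}\mathcal F_k\otimes\Omega^p .
$$
Define $\phi$ to be the identity $\mathcal F_k\otimes\Omega^p\to(\mathcal F_k\otimes\Omega^{p-1})\otimes\Omega$ for $p\ge1$, and zero for $p=0$.

This defines a morphism $\Sigma\to\mathfrak S$. Its composition with $\det$ is a translate of $x\mapsto\mathcal O(jx)$. The Abel–Jacobi map is surjective on fundamental groups, so $\kappa^{\otimes j}$ is trivial. By (4.2), $\kappa$ is trivial, a contradiction. ∎

*Proof of Theorem 1.3.* By Proposition 4.2, Theorem 1.1 applies to $(\mathcal M,J)$ with the Hitchin metric. Hence $\mathcal H^k(\mathcal M)=0$ for $k\ne n$, and $\mathcal H^n(\mathcal M)\cong H^n_!(\mathcal M)$. The latter space is zero by Proposition 4.3. ∎

*Proof of Corollary 1.4.* In both cases let $\mu=|x|^2/2$, where $x$ is the coordinate of the ambient flat space. There we have
$$
\omega=i\partial\bar\partial\mu,\qquad i\partial\mu\wedge\bar\partial\mu\le\mu\,\omega. \tag{4.3}
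$$
In case (i), (4.3) restricts to $M$.

In case (ii), the values of $d\mu\circ J$ on the orbit directions are multiples of the components of $m_{\mathbb R}$. They vanish on the level set, so (4.3) holds on the quotient. By the Kempf–Ness theorem, the quotient is the smooth affine variety $m_{\mathbb C}^{-1}(\zeta)/\!/G_{\mathbb C}$, embedded by the invariants $z$. We argue on each connected component, the case of dimension zero being trivial.

Put $u=\log(e+\mu)$. Then $\omega=i\partial\bar\partial e^u$, and by (4.3)
$$
i\partial\bar\partial u=\frac1{e+\mu}\Big(\omega-\frac{i\partial\mu\wedge\bar\partial\mu}{e+\mu}\Big)>0 .
$$
Condition (1.2) is clear in case (i), and follows from Lemma 4.1 in case (ii). Theorem 1.2 now applies. ∎

## References

[AJK] V. Apostolov, D. Jakobson, G. Kokarev, *An extremal eigenvalue problem in Kähler geometry*, J. Geom. Phys. 91 (2015).

[Bo] T. Bozec, *Irreducible components of the global nilpotent cone*, Int. Math. Res. Not. (2022).

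[CP] B. Cassano, F. Pizzichillo, *Self-adjoint extensions for the Dirac operator with Coulomb-type spherically symmetric potentials*, Lett. Math. Phys. 108 (2018); arXiv:1710.08200.

[Co] K. Corlette, *Flat $G$-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[Del] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[Dem] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book (2012).

[DR] P. Dimakis, F. Rochon, *Asymptotic geometry at infinity of quiver varieties*, preprint (2024).

[Dod] J. Dodziuk, *Eigenvalues of the Laplacian on forms*, Proc. Amer. Math. Soc. 85 (1982).

[Don] S. K. Donaldson, *Twisted harmonic maps and the self-duality equations*, Proc. London Math. Soc. 55 (1987).

[DF] H. Donnelly, C. Fefferman, *$L^2$-cohomology and index theorem for the Bergman metric*, Ann. of Math. 118 (1983).

[ES] J. Eells, J. H. Sampson, *Harmonic mappings of Riemannian manifolds*, Amer. J. Math. 86 (1964).

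[F] L. Fredrickson, *Exponential decay for the asymptotic geometry of the Hitchin metric*, Comm. Math. Phys. 375 (2020).

[G] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991).

[Ha1] T. Hausel, *Vanishing of intersection numbers on the moduli space of Higgs bundles*, Adv. Theor. Math. Phys. 2 (1998).

[Ha2] T. Hausel, *S-duality in hyperkähler Hodge theory*, in *The Many Facets of Geometry*, Oxford Univ. Press (2010).

[HHM] T. Hausel, E. Hunsicker, R. Mazzeo, *Hodge cohomology of gravitational instantons*, Duke Math. J. 122 (2004).

[HRV] T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).

[He] J. Heinloth, *The intersection form on moduli spaces of twisted $PGL_n$-Higgs bundles vanishes*, Math. Ann. 365 (2016).

[Hi1] N. J. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

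[Hi2] N. J. Hitchin, *$L^2$-cohomology of hyperkähler quotients*, Comm. Math. Phys. 211 (2000).

[JZ] J. Jost, K. Zuo, *Vanishing theorems for $L^2$-cohomology on infinite coverings of compact Kähler manifolds and applications in algebraic geometry*, Comm. Anal. Geom. 8 (2000).

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732, Springer (1979).

[KR] C. Kottke, F. Rochon, *$L^2$-cohomology of quasi-fibered boundary metrics*, Invent. Math. 236 (2024).

[La] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).

[MSWW] R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, *Asymptotic geometry of the Hitchin metric*, Comm. Math. Phys. 367 (2019).

[MS] S. Mozgovoy, O. Schiffmann, *Counting Higgs bundles and type A quiver bundles*, Compos. Math. 156 (2020).

[SS] G. Segal, A. Selby, *The cohomology of the space of magnetic monopoles*, Comm. Math. Phys. 177 (1996).

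[Se] A. Sen, *Dyon–monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\mathbb Z)$ invariance in string theory*, Phys. Lett. B 329 (1994).

[Si] C. T. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[VW] C. Vafa, E. Witten, *A strong coupling test of S-duality*, Nuclear Phys. B 431 (1994).
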